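# Fourier multipliers on $L^p$ and divergence of eigenfunction expansions on compact manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Operators which commute with the Laplacian of a closed manifold and are bounded on $L^p$, $p\neq2$, are described at high frequencies. Their kernels concentrate on local isometries, and their symbols are invariant under the geodesic flow. On a hyperbolic manifold every such operator is approximated by finite sums of Hecke operators composed with smooth functions of the Laplacian. As an application, we prove that no ordering and no grouping of the eigenfunctions makes all expansions converge in $L^p$, for any $p\ne2$, if the geodesic flow is ergodic and some open set is free of local Killing fields. The same holds on every non-arithmetic hyperbolic manifold.

## 1. Introduction

Let $(M,g)$ be a closed connected smooth Riemannian manifold of dimension $n\ge2$, and let $E$ be the square root of its positive Laplacian $\Delta$. Following Delgado and Ruzhansky [3], we call an operator *invariant*, or a *Fourier multiplier* relative to $E$, if it maps each eigenspace of $E$ into itself. In [3], boundedness on $L^2(M)$ and membership in Schatten classes are characterised through the resulting matrices, and sufficient conditions are given for nuclearity on $L^p(M)$. Here we study the restrictions which boundedness on $L^p(M)$ imposes on an invariant operator.

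The basic examples are the partial sums
$$P_\Lambda f=\sum_{j\in\Lambda}(f,e_j)e_j,$$
where $(e_j)$ is an orthonormal basis with $Ee_j=\lambda_je_j$, and $\Lambda$ is finite. Mityagin [10] and Kenig, Stanton and Tomas [8] deduced from Fefferman's ball multiplier theorem [5] that summation by increasing eigenvalue fails in $L^p$ for $p\ne2$. This says nothing about other summation orders. On a flat torus, sums over cubes converge for all $1<p<\infty$ by the theorem of M. Riesz. It is thus natural to ask for a good choice of the sets $\Lambda$ in other geometries. Fefferman, Hajduk and Robinson [6] point out that none is known for general bounded domains; see also [1].

We show that chaotic geodesic flows rule out every choice. For any orthonormal eigenbasis and any finite sets $\Lambda_k$ exhausting it, we obtain
$$\|P_{\Lambda_k}\|_{L^p\to L^p}\longrightarrow\infty\qquad(1\le p\le\infty,\ p\ne2).\tag{1.1}$$
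Theorem 7.1 proves this when the geodesic flow is ergodic and some non-empty open set is free of local Killing fields. It therefore applies to an open dense set of negatively curved metrics. It also covers every negatively curved real-analytic manifold other than the arithmetic locally symmetric ones. For metrics without local symmetries, one ergodic component of positive measure suffices.

The difficulty is that $P_\Lambda$ has no given microlocal structure, since $\Lambda$ may separate neighbouring eigenvalues arbitrarily. We show that the $L^p$ bound itself supplies such a structure. For example, let $T$ be invariant and bounded on $L^p$, $1<p<\infty$, $p\neq2$, on any closed hyperbolic manifold. Theorem 6.1 gives, along subsequences of $h\to0$,
$$T\chi(hE)=\sum_{\alpha}H_\alpha\,b_\alpha(hE)+R_h,\qquad \|R_h\|_{\mathrm{HS}}^2\le\varepsilon h^{-n}.\tag{1.2}$$
Here $\chi\in C_c^\infty(0,\infty)$ and $\varepsilon>0$ are arbitrary, the sum is finite, the $H_\alpha$ are Hecke operators, and the $b_\alpha$ are smooth. On ergodic manifolds without local symmetries, (1.2) holds with the single term $b(hE)$ (Theorem 5.2).

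Operators intertwining Laplacians have been related to geometry under other hypotheses: for order isomorphisms by Arendt, Biegert and ter Elst [2], and for Fourier integral operators by Zelditch [16]. Our proof uses several known ideas. Section 2 is based on Fefferman's argument and Meyer's lemma [5], and is related to the work of Lebedev and Olevskii [9] on idempotent multipliers. Lemma 3.1 is a large values argument of Halász–Montgomery type [11]. Lemma 4.2 is a form of velocity averaging [7], and the passage to tangent spaces follows [8, 10].

Section 2 contains the Euclidean ingredient. Sections 3 and 4 treat kernels and symbols on an arbitrary closed manifold. The two structure theorems are proved in Sections 5 and 6, and the divergence theorem in Section 7.

We write $d$ for the Riemannian distance and $\varepsilon_h\gg h$ for $\varepsilon_h/h\to\infty$. For a function $w$ on $TM$ we put $\widehat w(x,\xi)=\int_{T_xM}w(x,v)e^{-iv\cdot\xi}dv$. Subsequences are not relabelled.

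## 2. Fourier multipliers in Euclidean spaces

We begin by showing that a multiplier which is radial on a cone has no jumps, in an averaged sense.

**Proposition 2.1.** *Let $1<p<2$ and let $a$ be a Fourier multiplier of $L^p(\mathbb R^n)$. Let $\Theta\subset\mathbb S^{n-1}$ have positive measure, and let $m\in L^\infty(\mathbb R)$ have compact support in $(0,\infty)$. If $a(r\theta)=m(r)$ for almost all $r>0$, $\theta\in\Theta$, then*
$$\lim_{\delta\to0}\ \sup_r\ \inf_{c\in\mathbb C}\int_{-1}^1|m(r+\delta s)-c|^2ds=0.\tag{2.1}$$

*Proof.* Multiplier bounds, scalar or vector-valued, are preserved by invertible affine changes of variable and by weak-$*$ limits. We may assume that $(1,0,\dots,0)$ is a density point of $\Theta$.

*Step 1. If $\delta_k\to0$ and $m(r_k+\delta_k\,\cdot)\to f$ weak-$*$, then $f$ is constant.*

We may assume that $r_k$ stays in a compact subset of $(0,\infty)$. For a density point $\theta$ of $\Theta$ we have $a(r_k\theta+\delta_k\xi)\to f(\theta\cdot\xi)$ weak-$*$, because $(|r_k\theta+\delta_k\xi|-r_k)/\delta_k\to\theta\cdot\xi$ locally in $C^1$. Apply the Marcinkiewicz–Zygmund inequality for $a(\delta_kD)$ to modulated functions and pass to the limit. For any finite family of density points $\theta_i$ this gives
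$$\Big\|\Big(\sum_i|f(\theta_i\cdot D)\varphi_i|^2\Big)^{1/2}\Big\|_p\le C\Big\|\Big(\sum_i|\varphi_i|^2\Big)^{1/2}\Big\|_p.\tag{2.2}$$
We may apply the matrix $\operatorname{diag}(1,1/\varepsilon,\dots,1/\varepsilon)$ to all the $\theta_i$. As $\varepsilon\to0$, every vector $(1,s,0,\dots,0)$ is a limit of images of density points. Hence (2.2) holds in $\mathbb R^2$ for arbitrary vectors $\theta_i=(1,s_i)$.

If $f$ is not constant, its inverse Fourier transform $\check f$ is not supported at $0$. After a dilation, possibly negative, we have $2\in\operatorname{supp}\check f$. Choose $\varphi\in C_c^\infty(-\frac14,\frac14)$ with $|\check f*\varphi|\ge c>0$ on an interval contained in $(\frac74,\frac94)$.

For every $\varepsilon>0$, the Besicovitch construction [15, Ch. X, §1] gives rectangles $R_i$ of length one such that $|\bigcup R_i|\le\varepsilon\sum|R_i|$, while their translates by two units along the long sides are disjoint. Keeping a fixed proportion of them and rotating, we may assume that the translations are in directions $\theta_i=(1,s_i)$ with $|s_i|\le\frac1{10}$.

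Let $c_i$ be the centre of $R_i$. Put $\varphi_i(c_i+t\theta_i+u\theta_i^\perp)=\varphi(t)$ on $R_i$, and $\varphi_i=0$ elsewhere. Then $|f(\theta_i\cdot D)\varphi_i|\ge c$ on a fixed proportion of the translate of $R_i$. By (2.2) and Hölder's inequality,
$$\sum|R_i|\le C\int\Big(\sum 1_{R_i}\Big)^{p/2}\le C\varepsilon^{1-p/2}\sum|R_i|,$$
which is false for small $\varepsilon$.

*Step 2.* Take $\psi\in C_c^\infty(0,\infty)$ equal to one on $\operatorname{supp}m$. Since $\psi(\xi_1)a(\xi_1,\varepsilon\xi')\to m(\xi_1)$ weak-$*$, the function $m$ is a multiplier of $L^p(\mathbb R)$.

Suppose that (2.1) fails along $(r_k,\delta_k)$. By Step 1 we may assume that $m(r_k+\delta_k\,\cdot)$ tends weak-$*$ to a constant $c$. Set
$$q_k(s)=b(s)\big(m(r_k+\delta_ks)-c\big),$$
where $b\in C_c^\infty(\mathbb R)$ equals one on $[-1,1]$. Then $\|\check q_k\|_p$ is bounded above and $\|\check q_k\|_2$ is bounded below. Thus $|\check q_k(t_k)|\ge c_1>0$ for some $t_k$. Since $q_k\to0$ weak-$*$, we have $|t_k|\to\infty$.

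Choose $\varphi\in C_c^\infty(\mathbb R)$ with $\int\varphi=0$ and $\int\varphi(u)e^{iu}du=1$. The functions $G_k(s)=\int q_k(s-u/t_k)\varphi(u)du$ are supported in a fixed interval, and $\check G_k(t_k)=\check q_k(t_k)$. So $|G_k(s_k)|\ge c_2>0$ for some $s_k$. As $b$ is Lipschitz, it follows that
$$\Big|\int m(r_k+\delta_ks_k-\delta_ku/t_k)\,\varphi(u)\,du\Big|\ge c_3>0$$
for large $k$. This gives a non-constant weak-$*$ limit at the scales $\delta_k/|t_k|$, contrary to Step 1. $\square$

## 3. Kernels of invariant operators on $L^p(M)$

The aim of this section is to locate the kernel of an invariant operator to within one wavelength.

From now on $1<p<2$, unless stated otherwise. The approximation (1.2) for $p>2$ follows by taking adjoints. A *bounded family* is a sequence of invariant operators $T_h$, indexed by a sequence $h\to0$, with $\sup\|T_h\|_{L^p\to L^p}<\infty$.

Fix a sufficiently small $r_0>0$, less than a tenth of the injectivity radius. We recall the standard consequences of the wave parametrix and stationary phase [14, Chs. 4, 5]. For $\psi\in C_c^\infty(0,\infty)$, $|t|\le r_0$ and $d=d(x,y)$,
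$$\big|\big(e^{itE}\psi(hE)\big)(x,y)\big|\le C_Nh^{-n}\Big(1+\frac dh\Big)^{-\frac{n-1}2}\Big(1+\frac{|d-|t||}h\Big)^{-N}.\tag{3.1}$$
At $t=0$ each derivative costs a factor $h^{-1}$. Moreover, $h^n\psi(hE)(x,\exp_xhv)$ converges locally uniformly to the inverse Fourier transform of $\psi(|\xi|)$.

For a bounded family and a real $\chi\in C_c^\infty(0,\infty)$, consider the normalised kernel
$$u_h(x,y)=h^n\big(T_h\chi(hE)\delta_x\big)(y)=h^n\sum_j\chi(h\lambda_j)\overline{e_j(x)}\,(T_he_j)(y).$$
It satisfies $(\Delta_x-\Delta_y)u_h=0$ and
$$\int|u_h(x,y)|^pdy\le Ch^n,\qquad\int|u_h(x,y)|^{p'}dx\le Ch^n,\qquad|\partial^\nu u_h|\le C_\nu h^{-|\nu|}.\tag{3.2}$$
The first two bounds follow from (3.1) and the bounds for $T_h$ and $T_h^*$. For the third, apply $\psi(hE)$ in each variable, with $\psi=1$ on $\operatorname{supp}\chi$, and use Hölder's inequality. In particular,
$$\int|u_h(x,y)|^2dy\le Ch^n,\qquad\iint_{|u_h|<\eta}|u_h|^2\le C\eta^{2-p}h^n.\tag{3.3}$$

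We call measurable sets $\Omega_h\subset M\times M$ *heavy* if $\iint_{\Omega_h}|u_h|^2\ge ch^n$ for some $c>0$. For small fixed $\eta$, the sets $\Omega_h\cap\{|u_h|\ge\eta\}$ then have measure at least $c'h^n$.

**Lemma 3.1.** *Let $Z_h\subset\{|u_h|\ge\eta\}$ have measure at least $ch^n$, and put $\mu_h=h^{-n}1_{Z_h}dx\,dy$. There are $\rho,K,c'>0$ such that, for small $h$, the pairs $z=(x,y)$, $z'=(x',y')$ satisfying*
$$\rho\le d(x,x')\le2r_0,\qquad|d(x,x')-d(y,y')|\le Kh\tag{3.4}$$
*have $\mu_h\otimes\mu_h$-measure at least $c'$.*

*Proof.* By (3.2), both marginals of $\mu_h$ have uniformly bounded densities. Choose $\beta\in C_c^\infty(-r_0,r_0)$ with $\widehat\beta\ge0$ and $\widehat\beta(0)=1$. Choose $\psi\ge0$ equal to one on $\operatorname{supp}\chi$. The operator
$$\mathcal A=\int\beta(t)\,e^{-itE}\psi(hE)\otimes e^{itE}\psi(hE)\,dt$$
is non-negative on $L^2(M\times M)$. Invariance of $T_h$ gives $\mathcal Au_h=u_h$. With $\varphi=1_{Z_h}u_h/|u_h|$, the Cauchy–Schwarz inequality yields
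$$(\eta|Z_h|)^2\le|(\mathcal Au_h,\varphi)|^2\le\|u_h\|_2^2\,(\mathcal A\varphi,\varphi)\le Ch^n\iint_{Z_h\times Z_h}|\mathcal A(z,z')|.$$
Write $d=d(x,x')$ and $d'=d(y,y')$. By (3.1),
$$|\mathcal A(z,z')|\le Ch^{-n}d^{1-n}(1+|d-d'|/h)^{-1},$$
and this kernel is $O(h^\infty)$ for $d>2r_0$. Hence
$$\iint_{d\le2r_0}d^{1-n}(1+|d-d'|/h)^{-1}d\mu_h\,d\mu_h\ge c_1>0.$$
Since the first marginal is bounded, the region $d<\rho$ contributes $O(\rho)$, and the region $|d-d'|>Kh$ contributes $O(1/K)$. The integrand is bounded on the remaining region, and the lemma follows. $\square$

We call $z$ a *limit point* of $(\Omega_h)$ if $\liminf\operatorname{dist}(z,\Omega_h)=0$.

**Proposition 3.2.** *Let $(\Omega_h)$ be heavy. Along a subsequence there are points $(x_i^h,y_i^h)\in\Omega_h$ tending to $(x_i,y_i)$, $1\le i\le n$, a limit point $(x_0,y_0)$, and a small closed ball $B$ centred at $x_0$. There are also maps $f_h:B\to M$ converging in $C^\infty$ to an embedding $f$ with $f(x_0)=y_0$, such that the following hold.*

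*(i) On $B$ we have $0<d(x,x_i)<3r_0$ and $d(f_h(x),y_i^h)=d(x,x_i^h)$. The differentials of the functions $d(\cdot,y_i)$ are independent on $f(B)$.*

*(ii) For some $K$, the sets $\Omega_h\cap\{x\in B,\ d(y,f_h(x))\le Kh\}$ are heavy.*

*(iii) There is a set $S\subset B\times B$ of positive measure, away from the diagonal, such that $(x,f(x))$ is a limit point for all $(x,x')\in S$. If $\varepsilon_h\gg h$ and, along a subsequence,*
$$\varepsilon_h^{-1}\big(d(f_h(x),f_h(x'))-d(x,x')\big)\to F(x,x')$$
*locally uniformly off the diagonal, then $F=0$ almost everywhere on $S$.*

*Proof.* Apply Lemma 3.1 to $Z_h=\Omega_h\cap\{|u_h|\ge\eta\}$. By Hölder's inequality, the tuples $(z,z_1,\dots,z_n)$ for which every pair $(z,z_i)$ satisfies (3.4) have $\mu_h^{\otimes(n+1)}$-measure bounded below.

Discard the tuples for which the unit vectors pointing from $x$ to the $x_i$, or from $y$ to the $y_i$, have determinant of modulus less than $\varepsilon$. Both marginals are bounded, so the discarded measure tends to zero with $\varepsilon$, uniformly in $h$. By Fubini's theorem we can fix $z_i=(x_i^h,y_i^h)$ so that the admissible $z$ form a set $Z_h'$ with $\mu_h(Z'_h)\ge c$.

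Pass to a subsequence along which these points and the measures $\mu_h|_{Z_h'}$ converge. Let $(x_0,y_0)$ belong to the support of the limit measure. The maps
$$\Phi_h=\big(d(\cdot,x_i^h)\big)_{i=1}^n,\qquad\Psi_h=\big(d(\cdot,y_i^h)\big)_{i=1}^n$$
converge smoothly near $x_0$ and $y_0$ to local diffeomorphisms, which take the same value at these points. Put $f_h=\Psi_h^{-1}\Phi_h$ on a small ball $B$. Let $Z_h''$ be the part of $Z'_h$ with $x\in B$ and $y$ in a small fixed ball about $y_0$. On this set $|\Psi_h(y)-\Phi_h(x)|\le Ch$, and $\mu_h(Z_h'')$ is bounded below. This proves (i) and (ii).

Now apply Lemma 3.1 to $Z_h''$. Restrict $\mu_h\otimes\mu_h$ to the resulting pairs and project it to the variables $(x,x')$. The densities $\theta_h$ so obtained are bounded, and we may assume that they have a weak-$*$ limit $\theta\neq0$. Where $\theta_h>0$, the point $(x,f_h(x))$ is within $O(h)$ of $\Omega_h$, and $d(f_h(x),f_h(x'))-d(x,x')=O(h)$. Thus $\int|F|\theta=0$, and (iii) holds with $S=\{\theta>0\}$ after removing a null set. $\square$

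Let $A\subset B$ be the set of $x$ for which the slice $\{x':(x,x')\in S\}$ has positive measure. Then $|A|>0$.

**Lemma 3.3.** *In the situation of Proposition 3.2:*

*(a) $f^*g=g$ almost everywhere on $A$.*

*(b) Suppose that $x_i=y_i$ for $0\le i\le n$ and that $\varepsilon_h:=\max_id(x_i^h,y_i^h)\gg h$. Then there are vectors $Y_i\in T_{x_i}M$, not all zero, and a smooth vector field $Y$ on $B$ such that*
$$\nabla_xd(x,x_i)\cdot Y(x)+\nabla_{x_i}d(x,x_i)\cdot Y_i=0\qquad(x\in B,\ 1\le i\le n),\tag{3.5}$$
*and the Lie derivative $\mathcal L_Yg$ vanishes almost everywhere on $A$.*

*Proof.* A smooth function which vanishes almost everywhere on $S$ has zero gradient almost everywhere on $S$.

(a) Take $\varepsilon_h=1$ in (iii) and differentiate in $x$. For almost every $x\in A$, the inverse transpose of $Df(x)$ preserves the lengths of a set of unit covectors of positive measure. It is therefore an isometry.

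(b) By (i) and the inverse function theorem, $f$ is the identity. In local coordinates we may assume that $(y_i^h-x_i^h)/\varepsilon_h\to Y_i$. The identity $\Psi_h\circ f_h-\Psi_h=\Phi_h-\Psi_h$ shows that $(f_h-\mathrm{id})/\varepsilon_h$ converges smoothly to the solution $Y$ of (3.5). By the first variation formula, the limit in (iii) is
$$F(x,x')=\langle Y(x'),\dot\gamma\rangle-\langle Y(x),\dot\gamma\rangle,$$
where $\gamma$ is the unit speed geodesic from $x$ to $x'$. Differentiating in $x$ along $\gamma$ gives $\langle\nabla_{\dot\gamma}Y,\dot\gamma\rangle=0$ at $x$. For almost every $x\in A$ this holds for a set of directions of positive measure, and hence for all directions. $\square$

## 4. Symbols of invariant operators on $L^p(M)$

We next extract a scalar symbol from the part of the kernel near the diagonal. Put $w_h(x,v)=u_h(x,\exp_xhv)$.

**Theorem 4.1.** *Every bounded family has a subsequence for which there is a function $a$ on $T^*M\setminus0$, invariant under the geodesic flow, with the following properties for every $\chi$.*

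*(i) $w_h\to w$ in $L^2_{\rm loc}(TM)$, where $\widehat w=\chi(|\xi|)a$. Also $u_h(x,x)\to(2\pi)^{-n}\int\chi(|\xi|)a(x,\xi)d\xi$ in $L^2(M)$.*

*(ii) For almost every $x$, the function $\chi(|\xi|)a(x,\xi)$ is a Fourier multiplier of $L^p(T_xM)$.*

*(iii) If $0\le T_h\le I$, then $0\le a\le1$.*

We call $a$ the *symbol* of the subsequence. It is essential that the convergence in (i) is strong. We prove this first, in a form which also applies to the universal cover.

**Lemma 4.2.** *Let $X$ be $M$ or its universal cover. Suppose that functions $U_h$ on $X\times X$ satisfy*
$$(\Delta_x-\Delta_y)U_h=0,\qquad|\partial^\nu U_h|\le C_\nu h^{-|\nu|},\qquad\int_{d(x,y)\le r_0}|U_h(x,y)|^2dy\le Ch^n.$$
*Then a subsequence of $U_h(x,\exp_xhv)$ converges in $L^2_{\rm loc}(TX)$ to a function $w$. The norms $\|w(x,\cdot)\|_2$ are essentially bounded, and $\widehat w$ is invariant under the geodesic flow.*

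*Proof.* In a chart we may work with $w_h(x,v)=U_h(x,x+hv)$, since the change is $O(h)$ for bounded $v$. This function is bounded together with its derivatives $\partial_v^\nu(h\partial_x)^{\nu'}w_h$. Let $w$ be a weak-$*$ limit. The bound on $\|w(x,\cdot)\|_2$ follows by lower semicontinuity.

Writing $\Delta=-g^{ij}\partial_i\partial_j-b^i\partial_i$, we find
$$\begin{aligned}g^{ij}(x)\partial_{x_i}(h\partial_{x_j}-2\partial_{v_j})w_h={}&\frac{g^{ij}(x+hv)-g^{ij}(x)}h\,\partial_{v_i}\partial_{v_j}w_h\\&+\big(b^i(x)+b^i(x+hv)\big)\partial_{v_i}w_h-hb^i(x)\partial_{x_i}w_h.\end{aligned}\tag{4.1}$$
In the limit,
$$2g^{ij}\partial_{x_i}\partial_{v_j}w+v_k(\partial_kg^{ij})\partial_{v_i}\partial_{v_j}w+2b^i\partial_{v_i}w=0.$$
We have $b^j=\partial_ig^{ij}+g^{ij}\partial_i\log\sqrt{\det g}$, and the volume on $T_xX$ has density $\sqrt{\det g}$. The last equation therefore becomes
$$\big(2g^{ij}\xi_j\partial_{x_i}-(\partial_kg^{ij})\xi_i\xi_j\partial_{\xi_k}\big)\widehat w=0,$$
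which is the asserted invariance.

For strong convergence, fix $L\ge R\ge1$ and a ball $B(x_0,\delta)$. Let $W_h=\varphi w_h$, where $\varphi(x)$ is a standard cutoff equal to one on this ball and supported in its double. Freeze the coefficients at $G=(g^{ij}(x_0))$. For $|v|\le2L$ and small $h$, equation (4.1) gives
$$G^{ij}\partial_{x_i}(h\partial_{x_j}-2\partial_{v_j})W_h=F_h+\partial_{x_i}V_h^i,\qquad|F_h|\le C_{\delta,L},\quad|V_h|\le C\delta.$$
Here $V^i_h=(G^{ij}-g^{ij})(h\partial_{x_j}-2\partial_{v_j})W_h$, and all terms are supported over the double ball.

Denote the Fourier transform in $x$ by a tilde, with dual variable $\zeta$. Put $\theta=G\zeta/|G\zeta|$ and $\tau=h\,\theta\cdot\zeta/2$. For $|\zeta|\ge K$,
$$|(\theta\cdot\partial_v-i\tau)\widetilde W_h|\le C\big(K^{-1}|\widetilde F_h|+|\widetilde V_h|\big).$$
On the lines parallel to $\theta$ we use the inequality
$$\sup_{[-L,L]}|\phi|^2\le\frac1L\int_{-L}^L|\phi|^2+4L\int_{-L}^L|\phi'-i\tau\phi|^2,$$
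valid for real $\tau$. With Plancherel's theorem it gives
$$\int_{|\zeta|\ge K}\int_{|v|\le R}|\widetilde W_h|^2\le C\frac RL\delta^n+C_{R,L}\,\delta^{n+2}+C_{R,L,\delta}K^{-2}.$$
On $\{|\zeta|\le K,\ |v|\le R\}$ the functions $\widetilde W_h$ are equicontinuous, so they converge uniformly. Letting $K\to\infty$, we obtain
$$\limsup_{h\to0}\int_{B(x_0,\delta)}\int_{|v|\le R}|w_h-w|^2\le\delta^n\big(CR/L+C_{R,L}\delta^2\big).$$
Cover a compact set by $O(\delta^{-n})$ such balls. Then let $\delta\to0$, and finally $L\to\infty$. $\square$

*Proof of Theorem 4.1.* Apply Lemma 4.2 to $u_h$. Replacing $\chi$ by $\chi\psi$ amounts to applying $\psi(hE)$ in $y$. By (3.1) and the convergence stated after it, this multiplies $\widehat w$ by $\psi(|\xi|)$. A diagonal argument over cutoffs equal to one on $[1/j,j]$ thus defines $a$. The assertion about $u_h(x,x)=w_h(x,0)$ follows from equicontinuity in $v$. This proves (i).

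Let $x_0$ be a Lebesgue point of the $L^2$-valued function $x\mapsto w(x,\cdot)$, and use normal coordinates at $x_0$. For $\varphi_1,\varphi_2\in C_c(\mathbb R^n)$ put $\varphi_j^z(x)=\varphi_j((x-z)/h)$. Then
$$h^{-n}\big(T_h\chi(hE)\varphi_1^z,\varphi_2^z\big)=\det g(z)\iint w_h(z+hs,t-s)\varphi_1(s)\overline{\varphi_2(t)}\,ds\,dt+o(1).$$
Average over $|z|\le\delta$, let $h\to0$, and then let $\delta\to0$. The right side tends to $(w(x_0,\cdot)*\varphi_1,\varphi_2)$. The left side is bounded by $C\|\varphi_1\|_p\|\varphi_2\|_{p'}$, which proves (ii).

The left side is non-negative if $T_h\ge0$, $\chi\ge0$ and $\varphi_1=\varphi_2$. Applying this to $T_h$ and to $I-T_h$ proves (iii). $\square$

## 5. Invariant operators and local isometries

We now identify the maps of Proposition 3.2 by means of the curvature tensor $\mathrm{Rm}$.

Write $x\sim y$ if some linear isometry $T_xM\to T_yM$ preserves all the tensors $\nabla^k\mathrm{Rm}$. This is a closed equivalence relation. Let $\kappa_k$ assign to an orthonormal frame the components of $\mathrm{Rm},\dots,\nabla^k\mathrm{Rm}$ in that frame. We call $x$ *rigid* if some $\kappa_k$ is an immersion at the frames over $x$.

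The rigid points form an open set $\mathcal O$. In the canonical parallelism of the frame bundle, $d\kappa_k$ is determined by $\kappa_{k+1}$. Hence $\mathcal O$ is a union of equivalence classes. Each of these classes is finite, since the corresponding fibre of $\kappa_{k+1}$ is compact and discrete.

By Nomizu's theorem [12], on an open dense subset of $M$ the common kernel of the $d\kappa_k$ consists of the 1-jets of local Killing fields. Thus $\mathcal O\neq\emptyset$ whenever some non-empty open set carries no non-zero germ of a Killing field. If the metric is analytic, the existence of a non-rigid point gives a non-zero Killing field on the universal cover. Having a rigid point is an open dense condition on smooth metrics, since rigidity is ensured by a non-empty Zariski-open condition on a finite jet.

**Proposition 5.1.** *For every bounded family:*

*(i) If a closed set $F\subset M\times M$ contains no pair $x\sim y$, then $\iint_F|u_h|^2=o(h^n)$.*

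*(ii)* $\displaystyle\lim_{\delta\to0}\limsup_{h\to0}\ h^{-n}\iint_{x\in\mathcal O,\ h/\delta\le d(x,y)\le\delta}|u_h|^2=0.$

*Proof.* (i) Otherwise $F$ is heavy along a subsequence. Proposition 3.2 and Lemma 3.3(a) give a set $A$ of positive measure on which $(x,f(x))\in F$ and $f^*g=g$. At a density point of $A$, the smooth tensor $f^*g-g$ vanishes to infinite order. So $x\sim f(x)$ there, a contradiction.

(ii) Otherwise the indicated sets are heavy along a subsequence, with $\delta=\delta_h\to0$. By (3.3) they remain heavy when $x$ is restricted to a suitable compact subset of $\mathcal O$. All their limit points then lie on the diagonal over $\mathcal O$, and Lemma 3.3(b) applies with $A\subset\mathcal O$.

At a density point $x$ of $A$, the tensor $\mathcal L_Yg$ vanishes to infinite order. Hence $\mathcal L_Y\nabla^k\mathrm{Rm}(x)=0$ for all $k$. The tangent vector to the frame bundle determined by $(Y(x),\nabla Y(x))$ is thus annihilated by every $d\kappa_k$, so $Y(x)=0$. By (3.5), each $Y_i$ is orthogonal to a set of directions of positive measure. All the $Y_i$ vanish, which is a contradiction. $\square$

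We call $M$ *asymmetric* if almost every point is rigid and is equivalent to no other point. This holds, for example, if finitely many scalar curvature invariants embed $M$ in a Euclidean space.

**Theorem 5.2.** *Let $M$ be asymmetric and let $(T_h)$ be a bounded family with symbol $a$. For every $b\in C_c^\infty(0,\infty)$,*
$$\lim_{h\to0}(2\pi h)^n\|T_h\chi(hE)-b(hE)\|_{\rm HS}^2=\int_{T^*M}\big|\chi(|\xi|)a-b(|\xi|)\big|^2.$$
*If the geodesic flow is ergodic, then $a$ is a function of $|\xi|$, and the right side can be made arbitrarily small.*

*Proof.* Any weak limit of $h^{-n}|u_h|^2dx\,dy$ is carried by the relation $\sim$, by Proposition 5.1(i). Its first marginal is absolutely continuous by (3.3), so it is carried by the diagonal. With Proposition 5.1(ii), this gives
$$\lim_{K\to\infty}\limsup_{h\to0}\ h^{-n}\iint_{d(x,y)\ge Kh}|u_h|^2=0.\tag{5.1}$$
Theorem 4.1(i) and Plancherel's theorem now prove the formula for $b=0$. For general $b$, apply this case to the bounded family $T_h\chi(hE)-b(hE)$ with a larger cutoff. The last assertion follows from the invariance of $a$. $\square$

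## 6. The setting of locally symmetric spaces

Locally symmetric spaces have no rigid points, and they can have additional multipliers. Let $M=\Gamma\backslash X$, where $X$ is a symmetric space of negative curvature with isometry group $G$. Let $\mathcal C\subset G$ be the commensurator of $\Gamma$, which is countable.

For $\alpha\in\mathcal C$, the double coset $\Gamma\alpha\Gamma$ is a union of finitely many cosets $\Gamma\beta$. Denote their number by $\deg\alpha$. The *Hecke operator*
$$H_\alpha\delta_x=\sum_{\Gamma\beta\subset\Gamma\alpha\Gamma}\delta_{\beta x}$$
is invariant and bounded on every $L^p(M)$.

**Theorem 6.1.** *For every bounded family and every $\chi$, there are a subsequence and functions $m_\alpha$, $\alpha\in\Gamma\backslash\mathcal C/\Gamma$, such that*
$$\lim_{h\to0}(2\pi h)^n\Big\|T_h\chi(hE)-\sum_\alpha H_\alpha b_\alpha(hE)\Big\|_{\rm HS}^2=|M|\sum_\alpha\deg\alpha\int_{\mathbb R^n}|m_\alpha(|\xi|)-b_\alpha(|\xi|)|^2d\xi<\infty$$
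*whenever $b_\alpha\in C_c^\infty(0,\infty)$ and all but finitely many $b_\alpha$ vanish. In particular, the limit can be made arbitrarily small.*

The main step is to show that only commensurating isometries contribute. Let $N_h(\alpha,K)$ be the image in $M\times M$ of $\{(x,y):d(y,\alpha x)\le Kh\}$.

**Lemma 6.2.** *If $(\Omega_h)$ is heavy, then $\Omega_h\cap N_h(\alpha,K)$ is heavy along a subsequence, for some $\alpha\in\mathcal C$ and some $K$.*

*Proof. Step 1: approximation by isometries.* Lift the objects of Proposition 3.2 to $X$. The function $d^2$ is analytic on $X\times X$, so $f$ is analytic. By (iii), $f$ preserves distances on $B$. It is therefore the restriction of some $\alpha\in G$. Property (i) and analyticity give $y_i=\alpha x_i$.

Choose $\alpha_h$ in a small compact neighbourhood of $\alpha$ so as to minimise
$$\varepsilon_h=\max_id(y_i^h,\alpha_hx_i^h).$$
Then $\varepsilon_h\to0$. An isometry near the identity which fixes all the $x_i$ preserves the distance coordinates near $x_0$, and so is the identity. Hence $\alpha_h\to\alpha$.

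Suppose that $\varepsilon_h\gg h$. The proof of Lemma 3.3(b) applies to $\alpha_h^{-1}f_h$ and the points $\alpha_h^{-1}y_i^h$. The resulting field $Y$ is analytic by (3.5), and $\mathcal L_Yg$ vanishes on a set of positive measure. So $Y$ extends to a Killing field on $X$. Equation (3.5) then also holds with $Y(x_i)$ in place of $Y_i$, which forces $Y_i=Y(x_i)$. But now $\alpha_h\exp(\varepsilon_hY)$ gives an error $o(\varepsilon_h)$, contrary to minimality.

Thus $\varepsilon_h=O(h)$ along a subsequence. It follows that $d(f_h(x),\alpha_hx)=O(h)$ on $B$.

*Step 2: finite index.* Lift $u_h$ and apply Lemma 4.2 to $U_h(x,y)=u_h(x,\alpha_hy)$. The limit $w$ is non-zero, by Proposition 3.2(ii) and strong convergence.

Fix a left-invariant Riemannian metric on $G$. We may assume that, for all $\gamma,\gamma'\in\Gamma$, the ratio $\operatorname{dist}(\alpha_h\gamma\alpha_h^{-1},\gamma')/h$ is either bounded or tends to infinity. The elements $\gamma$ for which it is bounded for some $\gamma'$ form a subgroup $\Gamma_1$.

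For $\gamma\in\Gamma_1$ we can write $\alpha_h\gamma=\gamma'\alpha_h\exp(hY_h)$ with bounded Killing fields $Y_h$. If $Y$ is a limit of these, then
$$w(\gamma x,\gamma_*v)=w(x,v+Y(x)).$$
Therefore $|\widehat w|$ is $\Gamma_1$-invariant.

Let $\gamma_1,\dots,\gamma_k$ represent distinct cosets in $\Gamma_1\backslash\Gamma$. For $i\ne j$ and $\gamma'\in\Gamma$, the isometry $(\gamma'\alpha_h\gamma_j)^{-1}\alpha_h\gamma_i$ is at distance $\gg h$ from the identity. Along a subsequence it moves almost every point by $\gg h$, because fixed sets of non-trivial isometries and zero sets of non-zero Killing fields are null.

Consequently, for fixed $R$ and almost every $x$, the balls of radius $Rh$ about the points $\alpha_h\gamma_ix$ eventually have disjoint images in $M$. If $D$ is a bounded fundamental domain for $\Gamma$, then (3.3) gives
$$\sum_{i=1}^k\int_{\gamma_iD}\int_{|v|\le R}|w|^2\le C,$$
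uniformly in $k$ and $R$. So $|\widehat w|\in L^2(\Gamma_1\backslash T^*X)$.

The identity component $G^0$ is simple and acts transitively on $S^*X$. The geodesic flow is induced by right translations by a non-compact one-parameter subgroup. By the Howe–Moore theorem [17, Ch. 2], a vector of $L^2(\Gamma_1\backslash G)$ fixed by this subgroup is fixed by $G^0$. Applying this on almost every level $|\xi|=r$, we see that $|\widehat w|$ depends only on $|\xi|$. Since it is non-zero and square integrable, $\Gamma_1\backslash X$ has finite volume. Thus $\Gamma_1$ has finite index in $\Gamma$. As $\alpha\Gamma_1\alpha^{-1}\subset\Gamma$, we obtain $\alpha\in\mathcal C$.

*Step 3: removal of the dependence on $h$.* Write $\alpha_h=\alpha\exp(t_hY_h)$ with $t_h\ge0$ and $|Y_h|=1$. For $\gamma\in\Gamma_1$, the element $\exp(t_hY_h)\gamma\exp(-t_hY_h)$ is within $O(h)$ of $\gamma$. If $t_h/h$ were unbounded, a limit of the $Y_h$ would be a non-zero Killing field on $\Gamma_1\backslash X$. Bochner's theorem excludes this on a closed manifold of negative curvature. Hence $t_h=O(h)$, and Proposition 3.2(ii) completes the proof. $\square$

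*Proof of Theorem 6.1.* Enumerate representatives $\alpha_1,\alpha_2,\dots$ of the double cosets. Lemma 6.2 implies
$$\lim_{K\to\infty}\limsup_{h\to0}\ h^{-n}\iint_{(M\times M)\setminus\bigcup_{i\le K}N_h(\alpha_i,K)}|u_h|^2=0.\tag{6.1}$$
Indeed, otherwise these complements, with $K=K_h\to\infty$, would form a heavy family eventually disjoint from each fixed $N_h(\alpha,K)$.

By Lemma 4.2 and a diagonal argument, $u_h(x,\beta\exp_xhv)$ converges to some $w_\beta$ for every $\beta\in\mathcal C$. The function $\widehat w_\beta$ descends to a finite cover of $M$, on which the geodesic flow is ergodic. So $\widehat w_\beta=m_\beta(|\xi|)$, and $m_\beta$ depends only on the double coset of $\beta$.

For almost every $x$, the points $\beta x$ with $\beta\in\Gamma\backslash\mathcal C$ are distinct in $M$. Together with (6.1), this proves the formula when all $b_\alpha=0$. The corresponding limit for $H_\alpha b_\alpha(hE)$ is $b_\alpha(|\xi|)$ on the double coset of $\alpha$, and zero on the others. The general formula follows by applying the case already proved to the difference, with a larger cutoff. $\square$

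## 7. Applications to eigenfunction expansions in $L^p(M)$

We can now prove (1.1).

**Theorem 7.1.** *Let $M$ be a closed connected Riemannian manifold of dimension at least two which satisfies one of the following conditions.*

*(a) The geodesic flow is ergodic and $M$ has a rigid point.*

*(b) $M$ is locally symmetric, negatively curved and not arithmetic.*

*(c) $M$ is asymmetric and its geodesic flow has an ergodic component of positive Liouville measure.*

*Let $P_k$ be invariant orthogonal projections of finite rank which converge strongly to $I$ on $L^2(M)$. Then $\|P_k\|_{L^p\to L^p}\to\infty$ for every $1\le p\le\infty$ with $p\ne2$.*

By Pesin's theorem [13], the dynamical condition in (c) holds on every surface whose geodesic flow has positive entropy with respect to Liouville measure.

Let $\Sigma\subset S^*M$ be the ergodic component in case (c), and let $\Sigma=S^*M$ otherwise. On the cone over $\Sigma$, every symbol has the form $m(|\xi|)$. The proof rests on the following alternative.

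**Lemma 7.2.** *Under each of the conditions (a)–(c) there is an integer $J$ with the following property. For every bounded family of orthogonal projections with symbol $a$, either $m=0$ almost everywhere on $(0,\infty)$, or $m\ge1/J$ almost everywhere. If $M$ is asymmetric, one can take $J=1$.*

*Proof.* We first find a set $\mathcal B\subset M$ of positive measure and a measurable partition $\mathcal B=A_1\cup\dots\cup A_J$ such that
$$\iint_{\mathcal B\times(M\setminus\mathcal B)}|u_h|^2=o(h^n),\qquad\lim_{K\to\infty}\limsup_{h\to0}\ h^{-n}\iint_{A_i\times A_i,\ d\ge Kh}|u_h|^2=0.\tag{7.1}$$

If $M$ is asymmetric, take $\mathcal B=M$ and $J=1$, and use (5.1).

In case (b), Margulis's commensurator theorem [17, Ch. 6] says that $J=[\mathcal C:\Gamma]$ is finite. Let the $A_i$ be the images in $M$ of the translates of an open Dirichlet domain for $\mathcal C$. Their union has full measure. For $x\in A_i$, the other points of its $\mathcal C$-orbit lie in the other open sets $A_j$. Hence (7.1) follows from (6.1).

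In case (a), let $\mathcal B$ consist of the rigid points whose classes have at most $J$ elements. It has positive measure for large $J$. Order each class by means of a Borel injection $M\to\mathbb R$, and let $A_i$ consist of the $i$-th elements. These sets are Lebesgue measurable, since projections of Borel sets are. Let $\mu$ be any weak limit of $h^{-n}|u_h|^2dx\,dy$. By (3.3) and self-adjointness, both marginals of these measures have bounded densities. The weak convergence therefore persists after restriction to a product of measurable sets. Since $\mu$ is carried by $\sim$, it vanishes on $\mathcal B\times(M\setminus\mathcal B)$, and on $A_i\times A_i$ off the diagonal. With Proposition 5.1(ii), this proves (7.1).

Now take $\chi\ge0$, and put $Q=T_h\chi(hE)\ge0$ and $Q_{ij}=1_{A_i}Q1_{A_j}$. With $S_i=Q^{1/2}1_{A_i}$ we have
$$\|Q_{ij}\|_{\rm HS}^2=\operatorname{Tr}(S_iS_i^*S_jS_j^*)\le\|Q_{ii}\|_{\rm HS}\|Q_{jj}\|_{\rm HS}.$$
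Summing over $i,j$ and using the first part of (7.1), we obtain
$$\operatorname{Tr}\big(1_{\mathcal B}T_h\chi^2(hE)\big)=\|Q1_{\mathcal B}\|^2_{\rm HS}\le J\sum_i\|Q_{ii}\|_{\rm HS}^2+o(h^{-n}).$$
By Theorem 4.1(i) and the second part of (7.1), the limit of this inequality is
$$\int_{T^*M|_{\mathcal B}}\chi^2a\le J\int_{T^*M|_{\mathcal B}}\chi^2a^2.$$
If the flow is ergodic, this gives $m\le Jm^2$, since $\chi\ge0$ is arbitrary. In case (c) it gives $a=a^2$, since $J=1$ and $0\le a\le1$. In every case, $m$ takes its values in $\{0\}\cup[1/J,1]$.

By Theorem 4.1(ii) and Fubini's theorem, Proposition 2.1 applies to $\chi m$ in a suitable cotangent space. Suppose that both $\{m=0\}$ and $\{m\ge1/J\}$ have positive measure. Slide an interval of small length $2\delta$ from a density point of one set to a density point of the other. At some position each set occupies half of it. Taking $\chi=1$ on an open interval containing the two density points, we contradict (2.1). $\square$

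*Proof of Theorem 7.1.* Suppose that the norms are bounded along a subsequence. By self-adjointness and interpolation we may assume that $1<p<2$.

Fix a non-zero $\chi\ge0$. Let $s$ be the restriction of $\chi(|\xi|)$ to the cone over $\Sigma$, normalised so that $\int_{T^*M}\chi s=1$. Choose $\beta\in C_c(TM)$ with
$$\|\chi(|\xi|)\|_{L^2(T^*M)}\,\|\widehat\beta-s\|_{L^2(T^*M)}<\frac1{4J}.$$
Let $w_{k,h}$ be the rescaled kernel of $P_k\chi(hE)$, and set
$$D_k(h)=(2\pi)^n\operatorname{Re}\int_{TM}w_{k,h}\,\overline\beta.$$
This function is continuous in $h>0$. It vanishes for small $h$, because $P_k$ has finite rank. For fixed $h$ it tends, as $k\to\infty$, to the corresponding quantity for $I$, which exceeds $1/2$ when $h$ is small. We can therefore choose $h_k\to0$ with
$$D_k(h_k)=\frac1{2J}.$$
Regard $T_{h_k}=P_k$ as a bounded family, and pass to a subsequence with symbol $a$. Theorem 4.1 gives
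$$\Big|\int_{T^*M}\chi\,a\,s-\frac1{2J}\Big|<\frac1{4J}.$$
By Lemma 7.2, however, the integral is either $0$ or at least $1/J$. This contradiction proves the theorem. $\square$

**Corollary 7.3.** *Let $M$ satisfy (a), (b) or (c), and let $1\le p<\infty$, $p\neq2$. For any orthonormal eigenbasis and any finite sets $\Lambda_k$ exhausting it, $\sup_k\|P_{\Lambda_k}f\|_p=\infty$ for a residual set of $f\in L^p(M)$. In particular, no ordering of an orthonormal eigenbasis is a Schauder basis of $L^p(M)$. This applies to every closed real-analytic manifold of negative curvature which is not an arithmetic locally symmetric space.*

*Proof.* The divergence follows from Theorem 7.1 and the Banach–Steinhaus theorem. In negative curvature the geodesic flow is ergodic. If an analytic metric has no rigid point, then the isometry group of its universal cover is not discrete. By Eberlein's theorem [4], a closed negatively curved manifold with this property is locally symmetric. Thus (a) or (b) applies. $\square$

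On the torus, half-spaces and sublattices give bounded projections of intermediate density. These have no counterpart on an asymmetric manifold with ergodic flow.

**Corollary 7.4.** *Let $M$ be asymmetric with ergodic geodesic flow, and number the eigenfunctions by increasing eigenvalue. If $\Lambda\subset\mathbb N$ and $P_\Lambda$ is bounded on $L^p(M)$ for some $p\ne2$, then $\Lambda$ has natural density $0$ or $1$.*

*Proof.* We may assume that $1<p<2$. By Lemma 7.2, every symbol of the constant family $P_\Lambda$ is identically $0$ or identically $1$. For non-zero $\chi\ge0$, the quotient
$$\operatorname{Tr}\big(P_\Lambda\chi(hE)\big)\big/\operatorname{Tr}\chi(hE)$$
can therefore accumulate only at $0$ and $1$ as $h\to0$. It is continuous in $h$, so it converges. The limit is the value of the symbol and does not depend on $\chi$. Weyl's law gives the conclusion. $\square$

**Remark 7.5.** Theorem 6.1 includes arithmetic manifolds, but Theorem 7.1 does not. For them $[\mathcal C:\Gamma]=\infty$, and the finite partition used in Lemma 7.2 is unavailable. We leave (1.1) open in that case. The proof also gives no rate of growth in (1.1).
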